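\documentclass[12pt,aps]{revtex4}
\usepackage{amsmath,amssymb}
\def\artanh{\,{\rm artanh}\,}
\def\Tr{{\rm Tr}\,}
\def\Per{{\rm Per}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Z{{\mathcal Z}}
\begin{document}

\title{Condensation of Composite Bosons and their Critical Line
at Every Filling in a Strongly Coupled Lattice Fermi Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask at which temperature tightly bound fermion pairs on a lattice condense.
We study the attractive Hubbard model in dimension $d\ge3$ in the limit
$U\to\infty$, with $T_*=\sum_y t_{xy}^2/U$ held fixed. The hopping is spread
over many sites and has an exponential tail of large but finite range. For every
filling $0<n<2$ we prove that the pairs have off-diagonal long-range order below
the line $T_*(n-1)/\!\artanh(n-1)$, down to zero temperature, and exponentially
decaying correlations above it. The strip left undecided around the line shrinks
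to zero as the hopping spreads. The theorem covers exponential hopping in three
dimensions, and nearest-neighbor hopping with an arbitrarily weak tail in high
dimension. The proof uses no reflection positivity. It rests on an inequality for
permanents and a correlation inequality derived from real stability. Condensation
at a fixed finite $U$, and for purely nearest-neighbor hopping, is not proved.
\end{abstract}

\maketitle

\section{\bf Introduction}

A strong on-site attraction $U$ binds lattice fermions into pairs, which move with
an amplitude of order $t^2/U$. Kleinert and Xue \cite{KX} closed the hopping
expansion of this system by an approximate recursion. They found a composite boson
whose mass vanishes on the line $m^2g_cT_c=d/(2\ell)$. With $t=1/(2m\ell^2)$ and
$U=g/\ell^3$ this reads $T_c=2dt^2/U$, which is the half-filling value of the
mean-field line of Robaszkiewicz, Micnas and Chao \cite{RMC}. Neither calculation
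shows that the pairs condense.

The rigorous results on pair condensation in this model on ${\mathbb Z}^d$ concern
half filling. At $U=\infty$ the model is a Heisenberg antiferromagnet, and
reflection positivity gives order at low temperature \cite{DLS}. Mishra and
Senthilkumar \cite{MS} recently reached large finite $U$, for the ground state in
$d\ge2$ and for small positive temperature in $d\ge4$. They do not locate $T_c$.
Doping acts as a uniform field on the antiferromagnet and destroys reflection
positivity. The proofs of order for the Heisenberg ferromagnet and the dilute
hard-sphere gas \cite{OAI} avoid reflection positivity. They treat attracting or
dilute bosons, whereas the pairs here are dense and repel each other as strongly
as they hop. On the high-temperature side, Ueltschi \cite{Uel} proved analyticity
by a cluster expansion, which does not reach the critical line.

Here we prove condensation at every filling, including in $d=3$ at positive
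temperature, and we determine the critical temperature with its exact leading
constant. We know of no earlier proof of either statement for the doped model. The
formula for the line is that of Ref.~\cite{RMC}. What is new is that it describes
a true phase transition in finite dimension. All proofs are in Sec.~\ref{methods}.

\section{\bf Lattice fermions}

Let $\Lambda=({\mathbb Z}/L{\mathbb Z})^d$, and let $|\cdot|$ be the $\ell^1$
distance. With $n_x=n_{x\uparrow}+n_{x\downarrow}$, the attractive Hubbard
Hamiltonian at chemical potential $h-U/2$ is
\begin{equation}
H_U=-\sum_{x\ne y,\sigma}t_{xy}c^\dagger_{x\sigma}c_{y\sigma}
+\sum_x\Big[\frac U2\big(1-(n_x-1)^2\big)-h(n_x-1)\Big].
\label{HU}
\end{equation}
We write $t_{xy}=(UT_*p_{xy})^{1/2}$, where
\begin{equation}
p=(1-\lambda)p^0+\lambda q,\qquad
q_{xy}=c_R\sum_{k\in{\mathbb Z}^d}e^{-|x-y+Lk|/R},\qquad 0<\lambda\le1 .
\label{p}
\end{equation}
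Here $R$ is a positive integer and $c_R$ makes $\sum_yq_{xy}=1$. The core $p^0$ is
any symmetric, translation-invariant stochastic matrix of range at most $R$. We
call $\lambda q$ the tail and put $\varepsilon=\max p_{xy}$. The diagonal of $p$
does not enter (\ref{HU}).

The matrix $q$ has positive Fourier transform, so it is positive semidefinite. For
$L\ge R$ it also satisfies
\begin{equation}
q_{xy}\le e^{|x-x'|/R}q_{x'y},\qquad \max q_{xy}\le C_dR^{-d},\qquad
\sum_yq_{xy}|x-y|\le dR .
\label{q}
\end{equation}
For the lattice Laplacian of Ref.~\cite{KX} one has $p^0_{xy}=1/2d$ on neighbors,
and at $\lambda=0$ one has $T_*=2dt^2/U$. From now on $T_*=1$ and $\beta=1/T$.

\section{\bf Composite bosons}

The composite boson is $b_x=c_{x\downarrow}c_{x\uparrow}$, with occupation
$\nu_x=b_x^\dagger b_x$. Let $U\to\infty$ at fixed $\Lambda$, $T$, $h$ and $p$.
This is the limit of infinite coupling at constant $gT$ considered in
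Ref.~\cite{KX}. Singly occupied sites drop out, and terms beyond second order in
the hopping are $O(U^{-1/2})$. By degenerate perturbation theory the Gibbs state
converges to that of
\begin{equation}
H=-\sum_{x\ne y}2p_{xy}\big[b_y^\dagger b_x+\nu_x(1-\nu_y)\big]
-h\sum_x(2\nu_x-1),
\label{H}
\end{equation}
where the first sum is over ordered pairs. In Pauli matrices, with
$\sigma^3=2\nu-1$ and up to a constant,
\begin{equation}
H=\frac12\sum_{x\ne y}p_{xy}
\big(\sigma^3_x\sigma^3_y-\sigma^1_x\sigma^1_y-\sigma^2_x\sigma^2_y\big)
-h\sum_x\sigma_x^3 .
\label{spin}
\end{equation}
We write $\langle\cdot\rangle$ for the Gibbs state of $H$. We choose $h$ so that
$\langle n_x\rangle=n$, that is, $\langle\sigma^3_x\rangle=\delta:=n-1$.

\section{\bf Phase transition}

Put $T_n=\delta/\!\artanh\delta$, with $T_n=1$ at half filling.

\vskip0.2cm\noindent{\bf Theorem.} {\it
Fix $0<n<2$, $0<\lambda\le1$ and $\gamma>0$. There is an $\varepsilon_0>0$, and
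for every $d\ge3$ there are $R_0<\infty$ and $\varrho>0$, with the following
property. Let $R\ge R_0$ and $(1-\lambda)\max p^0_{xy}\le\varepsilon_0$. Then for
all sufficiently large $L$:

(a) for all $0<T\le T_n-\gamma$,
\begin{equation}
\frac1{|\Lambda|^2}\sum_{x,y}\langle b_x^\dagger b_y\rangle\ge\varrho\,;
\label{LRO}
\end{equation}

(b) for all $T\ge T_n+\gamma$,
$\ 0\le\langle b_x^\dagger b_y\rangle\le Ce^{-a|x-y|}$, where $C$ and $a>0$ do not
depend on $L$ or $T$.}
\vskip0.2cm

Let $T_c$ be the supremum of the temperatures at which the left side of
(\ref{LRO}) stays away from zero as $L\to\infty$. Restoring units, the theorem says
\begin{equation}
T_c=\frac{\sum_yt_{xy}^2}{U}\,
\Big[\frac{2(n-1)}{\ln\big(n/(2-n)\big)}+o(1)\Big].
\label{Tc}
\end{equation}
Two cases are included.

(i) For $\lambda=1$ there is no condition on the core. Equation (\ref{Tc}) then
holds in every $d\ge3$ as $R\to\infty$, with a transition at each large finite $R$.

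(ii) For the nearest-neighbor core and any fixed tail weight $\lambda>0$, the
condition reads $d\ge(1-\lambda)/2\varepsilon_0$. Equation (\ref{Tc}) then holds as
$R\to\infty$ and then $d\to\infty$.

The line of Ref.~\cite{KX} is thus the correct leading term at $n=1$ and is too
high at every other filling. Part (b) uses only that $\varepsilon$ is small, so it
also holds without a tail.

The theorem takes $U\to\infty$ before $L\to\infty$. In the presence of a pair field
the thermodynamic limit may be taken first. Add $-\eta\sum_x(b_x+b_x^\dagger)$ to
$H_U$, put $h=2\delta$, and let $\mu(U,\eta)$ be the lower limit of the expectation
of $b_x+b_x^\dagger$ as $L\to\infty$.

\vskip0.2cm\noindent{\bf Corollary.} {\it
Under the hypotheses of (a), $\ \liminf_{U\to\infty}\mu(U,\eta)\ge\varrho/2$ for
every $\eta>0$.}
\vskip0.2cm

The idea behind (a) is as follows. In a short interval of imaginary time, consider
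the tail hops whose two ends take part in nothing else. Their arrival sites can be
matched to their departure sites in any way without disturbing the rest of the
history, so their total weight is a permanent. Below $T_n$ such hops are plentiful.
Shifting the matching along a path carries one pair over an arbitrary distance, and
averaging over paths in $d\ge3$ keeps the cost bounded. This use of random paths
goes back to Refs.~\cite{BPP,AMM} and was brought to continuous symmetry breaking
by Garban and Spencer \cite{GS}.

\section{\bf Composite Fermions}

The composite fermions of Ref.~\cite{KX} have the form
$\Psi_\uparrow=\alpha c_\uparrow+\alpha'bc^\dagger_\downarrow$ and
$\Psi_\downarrow=\alpha c_\downarrow+\alpha'bc^\dagger_\uparrow$. Acting on the four
states of one site gives
\begin{equation}
\Psi_\downarrow\Psi_\uparrow=\alpha(\alpha+\alpha')\,b .
\end{equation}
For $\alpha(\alpha+\alpha')\ne0$ the theorem therefore also decides when their
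on-site pairs condense. This is the same transition, not a second one.

The fermions themselves stay gapped. Grover \cite{Grover} proved that adding or
removing one fermion costs a positive energy, uniformly in the volume, when
$U>2(1+\sqrt2)\sum_y|t_{xy}|$. In our limit the right side is only $O(U^{1/2})$.

\section{\bf Conclusion and Remarks}

At leading order in strong coupling, and for the hopping (\ref{p}), we have proved
that the pairs condense throughout the interior of the mean-field dome and nowhere
in its exterior. Through (\ref{spin}), this is also a proof of transverse order for
a spin-$\frac12$ antiferromagnet in a uniform field, up to the mean-field
saturation line.

Three limitations should be stated.
(i) Order at fixed finite $U$ and zero pair field is not proved. Fermion exchange
then gives signs to the histories that we use.
(ii) The tail is essential for (a), so the nearest-neighbor cubic lattice is not
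covered. Its $T_c$ is not expected to equal the mean-field value.
(iii) The constants $\varepsilon_0$, $R_0$ and $\varrho$ are far from optimal, and
we say nothing about critical exponents or the unitarity limit.

\section{\bf Methods}\label{methods}

Below, $C$ without a subscript denotes a constant that is independent of $d$, $R$
and $L$ when $T$ and $h$ are bounded. Let $S(r)$ be the entropy of a spin whose
Bloch vector has length $r$.

\vskip0.2cm\noindent{\bf Product states.}
The first lemma follows the measurement argument of Brand\~ao and Harrow
\cite{BH}.

\vskip0.1cm\noindent{\bf Lemma 1.} {\it
On a finite set $X$ let
$K=\frac12\sum_{x\ne y,\alpha}J^\alpha_{xy}\sigma^\alpha_x\sigma^\alpha_y
-h\sum_x\sigma^3_x$, with $J^\alpha$ real symmetric,
$|J^\alpha_{xy}|\le2\varepsilon$ and $\sum_y|J^\alpha_{xy}|\le2$. For vectors
$|v_x|\le1$ put
\[
\Phi(v)=T\sum_xS(|v_x|)-\frac12\sum_{x,y,\alpha}J^\alpha_{xy}v_x^\alpha v_y^\alpha
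+h\sum_xv_x^3 .
\]
Then $|T\ln\Tr e^{-\beta K}-\max\Phi|\le C\varepsilon^{1/3}|X|$.}

\vskip0.1cm\noindent{\it Proof.}
Product trial states give the lower bound. The diagonal of $J$ contributes only
$O(\varepsilon|X|)$.

For the upper bound let $\rho$ be the Gibbs state. Select each site independently
with probability $r$, and measure each selected spin along a uniformly chosen
coordinate axis. Let $v_x$ be the Bloch vector of an unselected site, conditioned on
all choices and outcomes. Put $v_x=0$ on selected sites. Discarding the selected
spins loses at most $\ln2$ of entropy each, and so does conditioning on their
outcomes. By subadditivity,
\[
S(\rho)\le2r|X|\ln2+\E\sum_xS(|v_x|).
\]

The terms of $K$ that touch selected sites have mean norm at most $Cr|X|$. The
remaining pair terms are $\frac12\sum\sigma_x^\alpha\phi_x^\alpha$, where
$\phi^\alpha_x=\sum_yJ^\alpha_{xy}\sigma^\alpha_y$ runs over unselected $y\ne x$.
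Subtract from $\phi_x^\alpha$ the recorded number
$3(1-r)r^{-1}\sum_yJ^\alpha_{xy}\sigma^\alpha_y$, summed over the sites $y\ne x$
measured along $\alpha$. The difference is
$\sum_yJ^\alpha_{xy}\xi_y\sigma_y^\alpha$, where the $\xi_y$ are independent,
centered, and of variance at most $4/r$. Hence the mean conditional variance of
$\phi_x^\alpha$ is at most $16\varepsilon/r$.

Factorizing $\sigma_x^\alpha\phi_x^\alpha$ therefore costs $C(\varepsilon/r)^{1/2}$
per site, and
\[
TS(\rho)-\Tr\rho K\le\E\Phi(v)+C\big(r+(\varepsilon/r)^{1/2}\big)|X| .
\]
Take $r=\varepsilon^{1/3}$. $\square$

\vskip0.2cm\noindent{\bf Mean-field free energy.}
For $X\subset\Lambda$ put $\partial X=\sum_{x\in X,\,y\notin X}p_{xy}$. Take
$J^3=p$ and $J^1=J^2=-p^\perp$ on $X$. Suppose that $p^\perp$ has nonnegative
entries and row sums at most $\theta$, and that $p\ge-\theta$ as a matrix. For
$|c|\le1$, apply the matrix inequality to the vector $v^3-c$. Apply
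$2v_x^\alpha v_y^\alpha\le(v_x^\alpha)^2+(v_y^\alpha)^2$ to the transverse
components. This gives
\begin{gather}
\Phi(v)\le|X|F(\theta,c)+\partial X,\label{F}\\
F(\theta,c)=\max_{|v|\le1}\Big[TS(|v|)+\frac\theta2|v|^2
+\big(h-(1+\theta)c\big)v^3+\frac{1+\theta}2c^2\Big].\nonumber
\end{gather}

Let $v_0(T)$ be the largest solution of $v=\tanh(v/T)$. Then $T<T_n$ is equivalent
to $|\delta|<v_0(T)$. Define the increasing bijection
\[
h(\delta)=2\delta\quad\text{if }|\delta|\le v_0,\qquad
h(\delta)=\delta+T\artanh\delta\quad\text{otherwise},
\]
and put $f(h)=F(1,\delta)$ at $h=h(\delta)$. This maximum is a Curie--Weiss problem
in the field $h-2\delta$. It is attained at a vector with $v^3=\delta$ and
$|v|=\max(v_0,|\delta|)$. For $T>T_n$ the maximizer is unique and equals
$(0,0,\delta)$.

For $p^\perp=p$, inserting this vector at every site gives
$\Phi\ge|X|f(h)-\partial X$. Let $H_X$ be the restriction of (\ref{spin}) to $X$.
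By Lemma~1 and (\ref{F}) with $\theta=1$,
\begin{equation}
\big|T\ln\Tr e^{-\beta H_X}-|X|f(h)\big|\le C\varepsilon^{1/3}|X|+\partial X .
\label{f}
\end{equation}

The same trial vector shows that $f(h')\ge f(h(\delta))+\delta\,(h'-h(\delta))$.
The exact pressure is convex in $h$, and its derivative is
$\langle\sigma^3_x\rangle$. Take difference quotients of step $u$ in (\ref{f}) with
$X=\Lambda$. If $C\varepsilon^{1/3}<u^2/2$, the value of $h$ that produces the
filling $n$ satisfies
\begin{equation}
h(\delta-u)-u\le h\le h(\delta+u)+u .
\label{match}
\end{equation}
So $h\to h(\delta)$ as $\varepsilon\to0$, uniformly in $L$ and in bounded $T$.

\vskip0.2cm\noindent{\bf The gain from tail hopping.}
Until the end of the proof of (a) we assume $T\le T_1:=T_n-\gamma$. Choose $h_1$
with $2|\delta|<h_1<2v_0(T_1)$. By (\ref{match}), $|h|\le h_1$ for small
$\varepsilon$, and this is all that we use about $h$.

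Choose $\theta\in[1-\lambda/2,1)$ so close to $1$ that
$h_1/(1+\theta)<v_0(T_1/\theta)$. For $\theta\le u\le1$ put
\[
g(u)=F\Big(u,\frac h{1+u}\Big)
=\max_{0\le r\le1}\Big[TS(r)+\frac u2r^2\Big]+\frac{h^2}{2(1+u)} .
\]
Then $g(1)=f(h)$, and
\[
2g'(u)=v_0(T/u)^2-\frac{h^2}{(1+u)^2}
\ge v_0(T_1/\theta)^2-\frac{h_1^2}{(1+\theta)^2}>0 .
\]
Hence $g(\theta)\le f(h)-3\Delta$, with a constant $0<\Delta\le1$ that depends only
on $n$, $\lambda$ and $\gamma$.

As in Ref.~\cite{LP}, we cut the system into boxes. Divide each coordinate circle
into $N\ge8$ intervals with lengths between $MR$ and $2MR$. The boxes form a torus
${\mathbb Z}_N^d$, and (\ref{q}) gives $\partial X\le d|X|/M$ for each box $X$.

Let $\Omega$ be a union of boxes. Let $H'$ be $H$ with the tail part of
$b_y^\dagger b_x$ halved whenever $x$ and $y$ lie in the same box of $\Omega$.
Inside such a box the transverse row sums are at most $1-\lambda/2\le\theta$. Also
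$p\ge-(1-\lambda)\ge-\theta$, because $q$ is positive semidefinite. So (\ref{F})
applies to $H'$ in that box.

Now delete, in both $H$ and $H'$, the bonds that leave a box of $\Omega$. This
changes each operator by at most $3\sum\partial X$ in norm, and the partition
function of the complement cancels in the ratio. Lemma~1, (\ref{F}) and (\ref{f})
give, for the partition functions $\Z'$ and $\Z$,
\[
T\ln(\Z'/\Z)\le\big(-3\Delta+C\varepsilon^{1/3}+Cd/M\big)|\Omega| .
\]
We fix $\varepsilon_0$ small, independently of $d$, and then $M$ large. We take $R$
so large that $\varepsilon\le2\varepsilon_0$. Then, for every $\Omega$,
\begin{equation}
\Z'/\Z\le e^{-\beta\Delta|\Omega|}.
\label{gain}
\end{equation}

\vskip0.2cm\noindent{\bf Histories and free hops.}
Expand $\Tr e^{-\beta H}$ in the first sum of (\ref{H}), as in Ref.~\cite{AN}. A
history consists of initial occupations and of events in $[0,\beta)$. For each
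ordered pair $x\ne y$ there are three kinds of event:
\begin{itemize}
\item core hops $b_y^\dagger b_x$, with rate $2(1-\lambda)p^0_{xy}$;
\item tail hops $b_y^\dagger b_x$, with rate $2\lambda q_{xy}$;
\item contacts $\nu_x(1-\nu_y)$, with rate $2p_{xy}$.
\end{itemize}
Each event touches both $x$ and $y$. An allowed history has weight equal to the
product of its rates times $e^{\beta h\sum_x\sigma^3_x}$. The total
$\sum_x\sigma_x^3$ is constant in time. The weights are positive and define a
probability $\P$. In the same way, all time-ordered correlations of $b$ and
$b^\dagger$ are sums of positive weights.

The event operators have norm one. By H\"older's inequality for traces, the joint
intensity of any $k$ distinct events under $\P$ is at most the product of their
rates.

Put $s=\Delta/3000$, so that $s<\beta$. A tail hop in $[0,s]$ is {\it free} if no
other event in $[0,s]$ touches either of its ends. Let $A$ be the set of arrival
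sites of the free hops and $B$ the set of their departure sites. A box $X$ is
{\it rich} if $|A\cap X|\ge c_1|X|$, where $c_1=s\Delta/2$. Otherwise it is
{\it poor}.

\vskip0.1cm\noindent{\bf Lemma 2.} {\it
Any $k$ given boxes are all poor with probability at most $\zeta^k$, where
$\zeta=2\exp[-c_1(MR)^d/6]$.}

\vskip0.1cm\noindent{\it Proof.}
Let $\Omega$ be the union of the boxes. Let $Q$ count the tail hops in $[0,s]$ that
have both ends in one box of $\Omega$. By H\"older's inequality and (\ref{gain}),
\[
\E\,2^{-Q}=\Z^{-1}\Tr e^{-sH'}e^{-(\beta-s)H}
\le(\Z'/\Z)^{s/\beta}\le e^{-s\Delta|\Omega|}.
\]
Therefore $\P(Q\le s\Delta|\Omega|)\le e^{-0.3s\Delta|\Omega|}$.

Call two events in $[0,s]$ a {\it couple} if they touch a common site of $\Omega$.
Take a maximal family of couples with no event in common, and let it have $j$
members. Its $2j$ events touch at most $4j$ sites. By maximality, any other
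non-free hop counted in $Q$ touches one of these sites within $\Omega$, and no two
such hops touch the same site of $\Omega$. So at most $6j$ of the hops counted in
$Q$ are not free.

The total rate of events touching a given site is at most $8$. Hence $j$ disjoint
couples exist with probability at most $(32s^2|\Omega|)^j/j!$. For
$j=\lceil s\Delta|\Omega|/12\rceil$ this is at most
$(384es/\Delta)^j\le e^{-j}$.

Outside these two exceptional events, $\Omega$ contains more than $c_1|\Omega|$
points of $A$, so some box is rich. The two events have total probability at most
$2e^{-c_1|\Omega|/6}\le\zeta^k$. $\square$

\vskip0.2cm\noindent{\bf An inequality for permanents.}
Let $A,B\subset\Lambda$ with $|A|=|B|$. We regard the elements of $A$ as rows. For
a placement $g:A\to\Lambda$ and a bijection $\pi:A\to B$, put
\[
w_g(\pi)=\prod_{u\in A}q_{g(u)\pi(u)} .
\]
The sum $\sum_\pi w_g(\pi)$ depends only on the multiset $g(A)$. Call it $\Per$
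when this multiset is $A$. Call it $\Per_{a\to a'}$ when the multiset is $A$ with
$a$ replaced by a second copy of $a'$.

\vskip0.1cm\noindent{\bf Lemma 3.} {\it
Let $a\ne a'$ be points of $A$. Let $\omega,\omega'$ be independent copies of a
random sequence of distinct points of $A$ that starts at $a$ and ends at $a'$. Let
$D$ be the total length of those steps of $\omega'$ that end at a point of
$\omega$. Then}
\begin{equation}
\Per^2\le\Per_{a\to a'}\,\Per_{a'\to a}\ \E\,e^{2D/R}.
\label{per}
\end{equation}

\noindent{\it Proof.}
Let $g_1$ place row $a$ at $a'$ and leave the other rows in place. The total weight
of $w_{g_1}$ is $\Per_{a\to a'}$. Let $I(\omega)$ consist of $a$ and the interior
points of $\omega$. Let $g_\omega$ place each interior row of $\omega$ at its
predecessor, place row $a$ at the predecessor of $a'$, and leave the other rows in
place. Then $g_\omega(A)=A$, and the Cauchy--Schwarz inequality gives
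\[
\Per^2=\Big(\sum_\pi\E\,w_{g_\omega}\Big)^2
\le\Per_{a\to a'}\ \E\sum_\pi\frac{w_{g_\omega}w_{g_{\omega'}}}{w_{g_1}} .
\]

For a row $u\in I(\omega)\cap I(\omega')$, bound
$q_{g_{\omega'}(u)\pi(u)}/q_{g_1(u)\pi(u)}$ by (\ref{q}). The distances that occur
are exactly the lengths of the steps counted in $D$. Hence
$w_{g_\omega}w_{g_{\omega'}}/w_{g_1}\le e^{D/R}w_g$. Here $g$ equals $g_\omega$ on
$I(\omega)$, equals $g_{\omega'}$ on $I(\omega')\setminus I(\omega)$, and leaves
all other rows in place.

Let $\omega''$ be $\omega'$ with the interior points of $\omega$ deleted. Change
$g$ into $g_2$ by placing each row of $\omega''$ other than $a$ at its predecessor
in $\omega''$. This includes row $a'$. The rows move by a total distance of at most
$D$, so $w_g\le e^{D/R}w_{g_2}$. Under $g_2$ the point $a$ is occupied twice, $a'$
is unoccupied, and every other point of $A$ is occupied once. So
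$\sum_\pi w_{g_2}=\Per_{a'\to a}$. $\square$

\vskip0.2cm\noindent{\bf Paths that rarely meet.}
We use the following theorem \cite{BPP,AMM}, stated in this form in Sec.~2 of
Ref.~\cite{GS}. There are constants $C,\alpha_0>0$ with this property. For every
$k$ there is a random increasing path in ${\mathbb Z}^3$ from $0$ to $(k,k,k)$ such
that two independent copies share $j$ or more edges with probability at most
$Ce^{-\alpha_0j}$.

\vskip0.1cm\noindent{\bf Lemma 4.} {\it
For $d\ge3$ there are $\alpha_d>0$ and $K_d<\infty$ such that any two vertices of
${\mathbb Z}_N^d$, $N\ge8$, are joined by a random self-avoiding nearest-neighbor
path $\Gamma$ with $\E\,e^{\alpha_d|\Gamma\cap\Gamma'|}\le K_d$. Here $\Gamma'$ is
an independent copy, and the intersection counts vertices.}

\vskip0.1cm\noindent{\it Proof.}
We have $2ke_1=k(e_1+e_2+e_3)+k(e_1-e_2-e_3)$, and similarly in the other
directions. So the two vertices can be joined by at most $2d$ reflected translates
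of the quoted random paths and at most $d$ single steps. We can take
$k\le N/4+1$, so each piece embeds in the torus. Erasing loops only removes
vertices.

Apart from at most $3d+1$ deterministic vertices, the path is covered by at most
$6d$ random sets $V$. Each $V$ consists of the starting points of the edges of one
piece in one direction. By the quoted theorem, $|V\cap V'|$ has an exponential
tail. For independent random sets $V$ and $W$,
\[
\E|V\cap W|^j=\!\sum_{x_1,\dots,x_j}\!\P(x_1,\dots,x_j\in V)\,
\P(x_1,\dots,x_j\in W)
\le\big(\E|V\cap V'|^j\,\E|W\cap W'|^j\big)^{1/2}.
\]
So all cross intersections also have uniformly bounded exponential moments.
H\"older's inequality completes the proof. $\square$

\vskip0.2cm\noindent{\bf Proof of (a).}
A {\it context} $c$ consists of the initial occupations, the sets $A$ and $B$, and
all events other than the free hops. Given $c$, every bijection $A\to B$ with any
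hopping times in $[0,s]$ gives an allowed history with the same context. The
context therefore has probability $w(c)\Per/\Z$, where $w(c)\ge0$ includes a factor
$(2\lambda s)^{|A|}$.

Take $a\in A$ and $x\in B$. Insert $b_a^\dagger b_x$ at time $s/2$, and match the
remaining points by free hops. This gives histories that contribute to
$\Z\langle b_a^\dagger b_x\rangle$, and distinct contexts give distinct histories.
Writing $\Per^{a,x}$ for the permanent without row $a$ and column $x$, we get
\begin{equation}
\sum_{c:\,a\in A,\,x\in B}w(c)\,\Per^{a,x}
\le2\lambda s\,\Z\,\langle b_a^\dagger b_x\rangle,\qquad
\Per_{a\to a'}=\sum_{x\in B}q_{a'x}\Per^{a,x}.
\label{open}
\end{equation}

Put $\kappa=e^{8dM}$ and $n_0=c_1(MR)^d$. Choose $R_0$ so large that
$\kappa\zeta\le\frac12$ and $1+2\kappa/n_0\le e^{\alpha_d}$. Fix boxes $X\ne Y$,
and let ${\cal G}$ be the event that both are rich. By Lemma~2,
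$\P({\cal G})\ge\frac12$.

For $c\in{\cal G}$ take $a\in A\cap X$ and $a'\in A\cap Y$. Draw a path of boxes
$\Gamma$ from $X$ to $Y$ by Lemma~4. Form $\omega$ by skipping the poor boxes and
choosing a uniform point of $A$ in each interior rich box. Form $\omega'$ from an
independent copy $\Gamma'$ in the same way.

For a rich box $W\ne X$ on $\Gamma'$, let $g_W$ be the number of steps of $\Gamma'$
back to the previous rich box. The step of $\omega'$ into $W$ has length at most
$4dMR\,g_W$. For interior $W$ it can end on $\omega$ only if $W\in\Gamma$. It then
does so with probability at most $1/n_0$, independently for different $W$. So the
expectation in (\ref{per}) is at most
\[
\Xi(c)=\E_{\Gamma,\Gamma'}\Big[\kappa^{g_Y}
\prod_{W}\big(1+\kappa^{g_W}/n_0\big)\Big],
\]
where $W$ runs over the rich interior boxes of $\Gamma\cap\Gamma'$.

Now average over $c$ at fixed $\Gamma$ and $\Gamma'$, and expand the product. The
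runs of $g_W-1$ poor boxes that precede distinct rich boxes are disjoint. By
Lemma~2, each selected box $W$, and also $Y$, contributes at most
$\sum_{g\ge1}\kappa^g\zeta^{g-1}\le2\kappa$. Thus
\[
\E[\Xi;{\cal G}]\le2\kappa\,\E(1+2\kappa/n_0)^{|\Gamma\cap\Gamma'|}
\le2\kappa K_d .
\]
Jensen's inequality gives $\E[\Xi^{-1/2};{\cal G}]\ge c_2:=(16\kappa K_d)^{-1/2}$.

Let $\overline{\Per}_{X\to Y}$ be the average of $\Per_{a\to a'}$ over
$a\in A\cap X$ and $a'\in A\cap Y$. Put
\[
I(X,Y)=\Z^{-1}\sum_{c\in{\cal G}}w(c)\,\overline{\Per}_{X\to Y}.
\]
By Lemma~3, $\Per_{a\to a'}+\Per_{a'\to a}\ge2\,\Per\ \Xi^{-1/2}$. Hence
\begin{equation}
I(X,Y)+I(Y,X)\ge2c_2 .
\label{lower}
\end{equation}

On the other hand, (\ref{q}) gives $q_{a'x}\le\kappa|Y|^{-1}\sum_{y\in Y}q_{yx}$,
and $|A\cap X|\ge c_1|X|$ on ${\cal G}$. So (\ref{open}) yields
\[
|X||Y|\,I(X,Y)\le\frac{2\lambda s\kappa}{c_1}
\sum_{a\in X}\sum_{y\in Y}\sum_xq_{yx}\langle b_a^\dagger b_x\rangle .
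\]
Sum over all ordered pairs $X\ne Y$. Use (\ref{lower}), $\sum_yq_{yx}=1$ and
$\sum_{X\ne Y}|X||Y|\ge|\Lambda|^2/2$. This proves (\ref{LRO}) with
$\varrho=c_1c_2/(4\lambda s\kappa)$. No constant depends on $T\le T_1$. $\square$

\vskip0.2cm\noindent{\bf A four-point inequality.}
For space-time points let $G(1,3)$ be the time-ordered expectation of
$b^\dagger(1)b(3)$. Let $G(1,2;3,4)$ be that of
$b^\dagger(1)b^\dagger(2)b(3)b(4)$. The next lemma uses the Lee--Yang structure of
the model, known from Ref.~\cite{SF} and, for fermions, from
Refs.~\cite{RMZT,MS}.

\vskip0.1cm\noindent{\bf Lemma 5.} {\it For four distinct points,}
\[
G(1,2;3,4)^{1/2}\le[G(1,3)G(2,4)]^{1/2}+[G(1,4)G(2,3)]^{1/2}.
\]

\noindent{\it Proof.}
Call a polynomial {\it stable} if it has no zeros when all its variables have
positive imaginary part. We use two standard facts \cite{COSW}. First, a nonzero
quadratic form with nonnegative coefficients is stable if and only if its matrix
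has exactly one positive eigenvalue. Second, products, limits, derivatives in
nonnegative directions, and setting variables to zero preserve stability, unless
they give the zero polynomial.

Write $e^{-\beta H}$ as a Trotter product. Encode each gate by a polynomial, with a
factor $z$ for each occupied outgoing leg and a factor $w$ for each empty incoming
leg. A bond gate gives
\[
z_1z_2+w_1w_2+(1+c)(z_1w_2+z_2w_1)+c(z_1w_1+z_2w_2),\qquad c\ge0 .
\]
Its coefficient matrix has eigenvalues proportional to $2+2c,\,0,\,-2c,\,-2$, so it
is stable. A field gate gives a positive combination of $z$ and $w$. At the points
$i=1,2$ insert the gate $u_i+b^\dagger$, and at $i=3,4$ the gate $1+u_ib$. These
give the stable polynomials $u_i(z+w)+zw$ and $z+w+u_i$.

Joining an outgoing leg to an incoming leg applies $\partial_z+\partial_w$ at
$z=w=0$. Join all legs and take the Trotter limit. We find that
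\[
u_1u_2+G(1,2;3,4)u_3u_4+G(1,3)u_2u_3+G(1,4)u_2u_4+G(2,3)u_1u_3+G(2,4)u_1u_4
\]
is stable. Its $4\times4$ matrix has exactly one positive eigenvalue, so its
determinant is nonpositive. Up to a positive factor the determinant is
$x^2+y^2+z^2-2xy-2yz-2zx$, with $x=G(1,2;3,4)$, $y=G(1,3)G(2,4)$ and
$z=G(1,4)G(2,3)$. This implies $\sqrt x\le\sqrt y+\sqrt z$. $\square$

\vskip0.2cm\noindent{\bf Proof of (b).}
We derive an inequality of the type introduced by Simon and by Aizenman and Simon
\cite{Simon}. Define
\[
\chi_0=\int_0^\beta G\big((0,0),(0,\tau)\big)d\tau,\qquad
k_0=\sum_{x\ne0}p_{0x}\langle b_x^\dagger b_0\rangle .
\]
The spectral representation and H\"older's inequality give
\begin{equation}
2\chi_0\le2\beta\int_0^1(n/2)^u(1-n/2)^{1-u}du=T_n/T .
\label{chi}
\end{equation}

Next, $k_0\to0$ as $\varepsilon\to0$, uniformly in $L$ and in
$T_n+\gamma\le T\le10$. To see this, multiply the transverse couplings by
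$\theta\in(1,2]$. By convexity, $|\Lambda|^{-1}T\ln\Z$ increases by at least
$2(\theta-1)k_0$. By Lemma~1 and (\ref{F})--(\ref{match}), the increase is at most
$F(\theta,\delta)-F(1,\delta)$, evaluated at $h(\delta)$, plus a term that vanishes
with $\varepsilon$. The $\theta$-derivative of the bracket in $F(\theta,\delta)$ is
$\frac12|v-(0,0,\delta)|^2$. It vanishes at the unique maximizer for $\theta=1$.
So $F(\theta,\delta)-F(1,\delta)=o(\theta-1)$, uniformly in $T$ by compactness.
Let $\varepsilon\to0$ and then $\theta\to1$.

Now take a history with $b^\dagger$ at $(0,0)$ and $b$ at $(y,\tau)$, where
$y\ne0$. The occupation of site $0$ is periodic in time, so at least one hop leaves
that site. Bounding $1$ by the number of such hops gives
\[
G\big((0,0),(y,\tau)\big)\le\sum_{x\ne0}2p_{0x}\int_0^\beta d\tau'\,
G\big((0,0),(x,\tau');(0,\tau'),(y,\tau)\big).
\]
For any $r>0$, Lemma~5 bounds the integrand by
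\[
(1+r)\,G\big((0,0),(0,\tau')\big)G\big((x,\tau'),(y,\tau)\big)
+(1+r^{-1})\,\langle b_x^\dagger b_0\rangle\,G\big((0,0),(y,\tau)\big).
\]
Let $\Sigma=\sup_\tau\sum_ye^{a|y|}G((0,0),(y,\tau))$, which is finite in finite
volume. The term $y=0$ is at most $1$. Summing over $y$ and using (\ref{chi}),
\begin{equation}
\Sigma\le1+\Big[(1+r)\frac{T_n}T\sum_xp_{0x}e^{a|x|}
+2(1+r^{-1})\beta k_0\Big]\Sigma .
\label{simon}
\end{equation}

For $T_n+\gamma\le T\le10$, choose $r$ small, then $\varepsilon$ small, then $a$
small compared with $1/R$. The bracket is then below $1$ uniformly in $L$ and $T$.
For $T\ge10$, take $r=1$ and use $k_0\le\frac12$. For small $a$ the bracket is then
at most $\frac12$. In both cases $\Sigma$ is uniformly bounded, which proves (b).
$\square$

\vskip0.2cm\noindent{\bf Proof of the Corollary.}
Let $f_U(\eta)$ and $f_\infty(\eta)$ be $|\Lambda|^{-1}T\ln\Z$ for (\ref{HU}) and
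(\ref{H}) in the field $\eta$. The proof of (a) applies to $h=2\delta$, since
$2|\delta|<h_1$.

We first pass from long-range order to a response, in the spirit of
Ref.~\cite{KT}. Let $O=\sum_x(b_x+b_x^\dagger)$, so that $\|O\|=|\Lambda|$ and
$\langle O^2\rangle\ge\varrho|\Lambda|^2$. From the zero-field Gibbs state $\rho$
form
\[
\rho_\pm=2A_\pm\rho A_\pm,\qquad A_\pm=\cos\big(\pi/4\mp O/2|\Lambda|\big).
\]
These two states are exchanged by a gauge rotation. Their mean equals the mean of
the two conjugates of $\rho$ by $e^{\pm iO/2|\Lambda|}$. Hence
$S(\rho_+)\ge S(\rho)-\ln2$, and the energy of $\rho_+$ differs from that of $\rho$
by $O(1)$. Moreover
$\Tr\rho_+O=\langle O\sin(O/|\Lambda|)\rangle\ge0.8\varrho|\Lambda|$. The
variational principle gives
\begin{equation}
f_\infty(\eta)-f_\infty(0)\ge0.8\varrho\eta-O(1/|\Lambda|).
\label{cusp}
\end{equation}

Next we compare $f_U$ with $f_\infty$. For the half-filled case see
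Ref.~\cite{Miyao}. Cut $\Lambda$ into boxes with sides between $l$ and $2l$. A
product of box Gibbs states bounds $f_U$ from below, because hopping between boxes
has zero expectation in it.

For the upper bound let $P_x$ project on single occupation of $x$. The operator
$h_{xy}=\sum_\sigma(c^\dagger_{x\sigma}c_{y\sigma}+{\rm h.c.})$ has norm $2$ and no
matrix elements between states in which neither site is singly occupied. So
$\pm h_{xy}\le u(P_x+P_y)+4/u$ for every $u>0$. Take $u=rU^{1/2}/2J$, with
$J=\sum_yp_{xy}^{1/2}$ and $0<r<1$. The hopping between boxes is then at least
\[
-\frac{rU}2\sum_xP_x-\frac{8J}r\sum{}'\,p_{xy}^{1/2},
\]
where the primed sum runs over bonds between boxes. As $l\to\infty$ this sum is
$o(|\Lambda|)$, uniformly in $U$.

In each box the limit $U\to\infty$ gives (\ref{H}), with $p$ replaced by $p/(1-r)$
in the upper bound. Let $U\to\infty$, then $l\to\infty$, then $r\to0$. This shows
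that $\limsup_L|f_U(\eta)-f_\infty(\eta)|\to0$ as $U\to\infty$, for each fixed
$\eta\ge0$.

By convexity, the expectation of $b_x+b_x^\dagger$ is at least
$[f_U(\eta)-f_U(0)]/\eta$. The Corollary now follows from (\ref{cusp}). $\square$

\end{document}
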